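\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsthm,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\begin{frontmatter}
\title{Logarithmic commensurability for self-similar sets in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We extend the Logarithmic Commensurability Theorem of Feng and Wang to self-similar sets with the open set condition in every dimension, which settles their problem for similarities.
We then show that a set generated by two systems that satisfy the open set condition and have multiplicatively independent ratios is a finite union of simplices.
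As a consequence, the integers $k$ for which a given subset of $\R^d$ is a $k$-reptile lie in finitely many classes modulo $d$-th powers.
\end{abstract}
\end{frontmatter}

\section{Introduction}
\label{sec:intro}

Let $\Phi$ be a finite set of contracting similarities of $\R^d$.
There is a unique nonempty compact set $E$ with $E=\bigcup_{\varphi\in\Phi}\varphi E$ \cite{Hut81}; we call $E$ \textbf{self-similar} and say that $\Phi$ \textbf{generates} $E$.
We always assume that $E$ has more than one point.
The system $\Phi$ satisfies the \textbf{open set condition} if there is a nonempty open set $O$ whose images $\varphi O$, for $\varphi\in\Phi$, are pairwise disjoint subsets of $O$.
Write $r(g)$ for the ratio of a similarity $g$, and let $\Gamma_\Phi$ be the multiplicative group generated by the ratios of the maps in $\Phi$.
A self-similar set has many generating systems, and this paper is concerned with how much of $\Gamma_\Phi$ is determined by the set itself.

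On the line, Feng and Wang \cite{FW09} considered systems with the open set condition whose maps share one linear part.
Their Logarithmic Commensurability Theorem says that, when $E$ has dimension less than $1$, the ratio of any similarity taking $E$ into itself is a rational power of the common ratio.
They asked for a generalisation to higher dimensions \cite[Open Question~2]{FW09}.
Elekes, Keleti, and M\'ath\'e \cite{EKM10} gave one under the \textbf{strong separation condition}, that is, when the sets $\varphi E$ are pairwise disjoint; Zhang \cite{Zha26} has a second proof for generating systems.
Under the open set condition, Deng and Lau \cite{DL17} studied the homogeneous generating systems of sets that are totally disconnected or have a suitable totally disconnected section by a line.
We assume only the open set condition.
The set may be connected, and the maps may have unequal ratios and arbitrary orthogonal parts.
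(A related conjecture of Feng, Huang, and Rao \cite{FHR14}, on affine embeddings of one Cantor set in another, is not treated here.)

A second motivation is the theorem of Cobham \cite{Cob69} that a set of natural numbers recognised by finite automata in two multiplicatively independent bases is eventually periodic.
Call a finite union of closed simplices a \textbf{polyhedron}.
Adamczewski and Bell \cite{AB11} on the line, and Chan and Hare \cite{CH14} and Charlier, Leroy, and Rigo \cite{CLR15} in $\R^d$, showed that a compact set described by automata in two independent integer bases is a polyhedron.
There are also versions for subsets of lattices \cite{CES26} and for tilings with finitely many local patterns \cite{CD08}.
A general self-similar set has no underlying lattice, and its pieces may meet in infinitely many relative positions.
We show that the conclusion survives nonetheless.

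The most delicate case is that of tiles.
For $k\geqslant 2$, a compact set with nonempty interior is a \textbf{$k$-reptile} if it is the union of $k$ mutually congruent sets that are similar to it and have disjoint interiors; we then call $k$ an \textbf{order} of the set.
Gr\"unbaum asked whether a planar set can have both $2$ and $3$ as orders \cite[Problem~C17]{CFG91}.
After a partial result of Ngai, Sirvent, Veerman, and Wang \cite{NSVW00}, Colthurst \cite{Col26} showed, with the aid of a computer, that it cannot.
We obtain a restriction on the whole set of orders, in every dimension.

Tiles do not obey commensurability in its naive form.
For example, let $A$ be the union of the four closed axis-parallel unit squares centred at $(1,0)$, $(1,1)$, $(0,1)$, and $(-1,1)$, and put
\begin{equation}\label{eq:example}
T=\{0\}\cup\bigcup_{n\geqslant 0}3^{-n}A .
\end{equation}
The sets $T$ and $-T$ tile the square $[-3/2,3/2]^2$, so each unit square is tiled by two copies of $T/3$.
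Hence $T=A\cup T/3$ is a $9$-reptile.
It is not a polyhedron, since for $v=(1,-2/5)$ it contains every point $3^{-n}v$ and no point $\frac75 3^{-n}v$.
If we retile one of the four squares with eight copies of $T/6$, we get a second generating system with the open set condition, whose ratios are $1/3$ and $1/6$.
Thus, for a tile that is not a polyhedron, we can only expect two ratio groups to have a nontrivial intersection.

Section~\ref{sec:tools} contains a compactness lemma and the facts about local symmetries that we need.
We state our theorems in Section~\ref{sec:results} and prove them in Section~\ref{sec:pf}.

\section{Pieces and local symmetries}
\label{sec:tools}

In this section $E$ is generated by a system $\Phi$ with the open set condition, and is scaled to have diameter $1$.
For a word $w$ in the elements of $\Phi$, we write $\varphi_w$ for the corresponding composition and call $\varphi_wE$ a \textbf{piece}.
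Every point of $E$ lies in arbitrarily small pieces.
Balls $B(x,t)$ are open unless we say otherwise, and $\frac12B$ denotes the ball concentric with $B$ of half the radius.
Convergence of similarities always takes place in the Lie group of similarities, so limits have positive ratio.

Let $\alpha$ be the Hausdorff dimension of $E$.
For a similarity $g$, let $\mu_g$ be the restriction of $\alpha$-dimensional Hausdorff measure to $gE$, and put $\mu=\mu_{\id}$.
The following facts are standard; see \cite[\S5]{Hut81} and \cite[Theorem~4.14]{Mat95} for (a), and Schief \cite{Sch94} for (b).

\begin{theorem}[Open set condition]\label{thm:osc}
\leavevmode
\begin{enumerate}
\item The sets $\varphi E$, for $\varphi\in\Phi$, meet pairwise in $\mu$-null sets.
There are constants $c,C>0$ such that $\mu(B(y,t))\leqslant Ct^\alpha$ for every ball, and $\mu(B(y,t))\geqslant ct^\alpha$ whenever $y\in E$ and $t\leqslant1$.
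\item The open set $O$ can be chosen to meet $E$.
\end{enumerate}
\end{theorem}

We have $\mu_g=r(g)^\alpha g_*\mu$.
Hence $\mu_g$ depends weakly continuously on $g$ and satisfies the same two bounds, the lower one for $y\in gE$ and $t\leqslant r(g)$.

\begin{lemma}\label{lem:compact}
Let $\lambda$ be the least ratio in $\Phi$, let $\varepsilon>0$, and let $K$ be a closed ball.
Let $(h_n)$ be a sequence of similarities with $r(h_n)>\varepsilon$.
After passing to a subsequence, there are an integer $p$ and maps $g_{n,i}=h_n\varphi_{w(n,i)}$, for $1\leqslant i\leqslant p$, such that:
\begin{enumerate}
\item $\lambda\varepsilon\leqslant r(g_{n,i})\leqslant\varepsilon$, and $g_{n,i}$ converges to a similarity $g_i$;
\item each set $g_{n,i}E$ meets $K$, and $h_nE\cap K=\bigcup_i g_{n,i}E\cap K$;
\item $\sum_i\mu_{g_{n,i}}\leqslant\mu_{h_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the words $w$ with $r(h_n\varphi_w)\leqslant\varepsilon$ such that no proper initial segment of $w$ has this property.
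The sets $h_n\varphi_wE$ have union $h_nE$ and meet pairwise in null sets.
Keep those that meet $K$.
Each has measure at least $(\lambda\varepsilon)^\alpha\mu(E)$ and lies within distance $\varepsilon$ of $K$, so the upper bound for $\mu_{h_n}$ bounds their number independently of $n$.
The corresponding maps lie in a fixed compact set of similarities, and the lemma follows.
\end{proof}

We say that a similarity $\eta$ \textbf{preserves $E$ on} an open set $U$ if
\[
y\in E\iff\eta y\in E\qquad\text{for all }y\in U .
\]
In that case $\eta^{-1}$ preserves $E$ on $\eta U$; and if $\eta'$ preserves $E$ on $\eta U$, then $\eta'\eta$ preserves $E$ on $U$.

\begin{lemma}\label{lem:preserve}
Each map $\varphi_w$ preserves $E$ on $O$.
If $\eta_n\to\eta$ and each $\eta_n$ preserves $E$ on an open set $U$, then so does $\eta$.
\end{lemma}

\begin{proof}
We have $E\subseteq\overline O$.
For distinct $\varphi,\varphi'\in\Phi$, the open set $\varphi O$ misses $\varphi'O$, and hence misses $\varphi'E$.
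So $\varphi$ preserves $E$ on $O$, and the first claim follows because $\varphi O\subseteq O$.

Now let $y\in U$.
If $y\in E$ then $\eta y=\lim\eta_ny\in E$.
If $\eta y\in E$ then the points $\eta_n^{-1}\eta y$ tend to $y$, so they eventually lie in $U$ and therefore in $E$.
Thus $y\in E$.
\end{proof}

The Lie algebra of the group of similarities consists of the vector fields
\[
\xi(y)=(aI+S)y+b,
\]
where $a\in\R$, the matrix $S$ is skew-symmetric, and $b\in\R^d$.
We have $r(\exp\xi)=e^a$.
The field is called \textbf{dilating} if $a\neq0$; it is then a bijective affine map.
Let $\g_x$ be the set of fields $\xi$ in this Lie algebra such that, on some fixed ball about $x$, the map $\exp(\tau\xi)$ preserves $E$ for all real $\tau$ near $0$.
The next proof is a local form of the usual proof of Cartan's closed subgroup theorem.

\begin{lemma}\label{lem:cartan}
The set $\g_x$ is a vector space, and $\g_x\subseteq\g_y$ for all $y$ near $x$.
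Suppose that $(\gamma_n)$ is a convergent sequence of similarities, all preserving $E$ on one ball about $x$, and that $r(\gamma_n)$ is not eventually constant.
Then $\g_x$ contains a dilating field.
\end{lemma}

\begin{proof}
We begin with a claim.
Suppose that the maps $\exp\xi_n$ preserve $E$ on one ball $B$ about $x$, and that $m_n\xi_n\to\xi$ for some real numbers $m_n\to\infty$.
Then $\xi\in\g_x$.
Indeed, after halving $B$, the maps $\exp(-\xi_n)$ also preserve $E$ on $B$ for large $n$.
If $|\tau|$ is small and $n$ is large, then $\exp(l\xi_n)$ maps $\frac12B$ into $B$ for all $|l|\leqslant|\tau|m_n+1$.
By composition, $\exp(\lfloor\tau m_n\rfloor\xi_n)$ preserves $E$ on $\frac12B$, and so does its limit $\exp(\tau\xi)$.

Clearly $\g_x$ is closed under scalar multiplication.
For $\xi,\xi'\in\g_x$, the claim applied with $\exp\xi_n=\exp(\xi/n)\exp(\xi'/n)$ and $m_n=n$ gives $\xi+\xi'\in\g_x$.
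So $\g_x$ is a vector space.
Let $\beta_1,\dots,\beta_q$ be a basis.
These finitely many fields lie in $\g_y$ for all $y$ near $x$.

Let $\gamma=\lim\gamma_n$ and $\eta_n=\gamma^{-1}\gamma_n$.
Then $\eta_n\to\id$ and, by Lemma~\ref{lem:preserve}, these maps preserve $E$ on one ball about $x$ for large $n$.
Let $\mathfrak m$ be a complement of $\g_x$ in the Lie algebra.
By the inverse function theorem we can write
\[
\eta_n=\exp(\tau_{n,1}\beta_1)\cdots\exp(\tau_{n,q}\beta_q)\exp\xi_n ,
\]
where $\tau_{n,i}\to0$, $\xi_n\in\mathfrak m$, and $\xi_n\to0$.
Hence the maps $\exp\xi_n$ also preserve $E$ on one ball about $x$ for large $n$.
If $\xi_n\neq0$ infinitely often, the claim puts a limit point of $\xi_n/\|\xi_n\|$ in $\g_x\cap\mathfrak m$, which is impossible.
So $\xi_n=0$ for large $n$.
Since $r(\eta_n)\neq1$ infinitely often, some $\beta_i$ is dilating.
\end{proof}

\section{Results}
\label{sec:results}

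We first record what was known about self-embeddings.

\begin{theorem}\cite{FW09,EKM10}\label{thm:known}
Let $\Phi$ generate $E\subset\R^d$, and let $f$ be a similarity with $fE\subseteq E$.
Then some positive integer power of $r(f)$ lies in $\Gamma_\Phi$ in each of the following cases:
\begin{enumerate}
\item $d=1$, the maps in $\Phi$ have a common linear part and satisfy the open set condition, and $E$ has dimension less than $1$;
\item $\Phi$ satisfies the strong separation condition.
\end{enumerate}
\end{theorem}

\begin{theorem}[Self-embeddings]\label{thm:embed}
Let $E\subset\R^d$ be generated by a system $\Phi$ with the open set condition, and suppose that $E$ has empty interior in its affine hull.
If $f$ is a similarity with $fE\subseteq E$, then some positive integer power of $r(f)$ lies in $\Gamma_\Phi$.
\end{theorem}

The hypothesis on the interior is necessary, since otherwise every sufficiently small ratio occurs.

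\begin{corollary}\label{cor:span}
Let $E$ have empty interior in its affine hull.
Then the $\Q$-span of $\log\Gamma_\Phi$ is the same for all systems $\Phi$ that generate $E$ and satisfy the open set condition.
\end{corollary}

Our main theorem needs no hypothesis on the interior.

\begin{theorem}[Independent generating systems]\label{thm:cobham}
Let $E\subset\R^d$ be generated by each of two systems $\Phi$ and $\Psi$ that satisfy the open set condition.
If $\Gamma_\Phi\cap\Gamma_\Psi=\{1\}$, then $E$ is a polyhedron.
\end{theorem}

A cube has two such systems.
The set $T$ in \eqref{eq:example} shows that it is not enough to assume that $\log\Gamma_\Phi$ and $\log\Gamma_\Psi$ have different $\Q$-spans.

\begin{theorem}[Orders of a reptile]\label{thm:reptile}
Let $T\subset\R^d$ be a reptile.
Then either all orders of $T$ are powers of one integer, or $T$ is a polyhedron.

In both cases there is a finite set $D$ of positive integers such that every order of $T$ has the form $am^d$ with $a\in D$ and $m$ an integer.
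\end{theorem}

\begin{corollary}\label{cor:primes}
For $d\geqslant2$, a reptile in $\R^d$ has only finitely many prime orders, and it has $O(N^{1/d})$ orders up to $N$.
\end{corollary}

The implied constant depends on the reptile, and the cube shows that the exponent is sharp.
Any given $a$ can occur in $D$: the box with sides $1,a^{1/d},\dots,a^{(d-1)/d}$ has every integer $am^d>1$ as an order.
Our bound on the size of $D$ depends on $T$, so Theorem~\ref{thm:reptile} does not decide Gr\"unbaum's question about the orders $2$ and $3$ for $d\geqslant3$.

Both corollaries are immediate, so it remains to prove Theorems~\ref{thm:embed}, \ref{thm:cobham}, and \ref{thm:reptile}.

\section{Applying blow-up arguments}
\label{sec:pf}

As in \cite{FW09,EKM10}, commensurability will come from showing that certain similarities of bounded size cannot have accumulating ratios.
We obtain this by taking limits of magnifications of $E$, in the manner of Furstenberg's microsets \cite{Fur08}.
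In Theorem~\ref{thm:cobham} we choose the point at which to magnify as in Federer's dimension reduction \cite{Fed70}.

\subsection{Self-embeddings}

In this subsection we prove Theorem~\ref{thm:embed}.
Choose $O$ to meet $E$.
Every similarity taking $E$ into itself maps the affine hull of $E$ onto itself.
After intersecting $O$ with this hull, we may assume that the hull is $\R^d$.
If $z\in E\cap O$ then all the points $\varphi_wz$ lie in $E\cap O$, so $E\cap O$ is dense in $E$.

\begin{lemma}\label{lem:dense}
Let $A\subseteq E$ be compact with $\mu(A)>0$, and let $\delta>0$.
Then there is a word $w$ with $r(\varphi_w)<\delta$ such that every point of $E$ is within distance $\delta$ of $E\cap\varphi_w^{-1}A$.
\end{lemma}

\begin{proof}
Consider the pieces $\varphi_wE$ that meet $A$, where $w$ has length $n$.
They cover $A$, meet pairwise in null sets, and lie in neighbourhoods that shrink to $A$.
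Their total measure therefore tends to $\mu(A)$ as $n\to\infty$.
So we can choose long words $w$ for which
\[
\frac{\mu(E\setminus\varphi_w^{-1}A)}{\mu(E)}=\frac{\mu(\varphi_wE\setminus A)}{\mu(\varphi_wE)}
\]
is as small as we please.
Now use the lower bound in Theorem~\ref{thm:osc}(a).
\end{proof}

Let $W$ be the set of vectors $v$ such that the indicator function of $E$ is constant on every segment $[y,y+\tau v]$ contained in $O$.
This is a local condition.
A short step along $v+v'$ can be replaced by one along $v$ followed by one along $v'$, so $W$ is a linear subspace.
Since $\varphi_wO\subseteq O$ and $\varphi_w$ preserves $E$ on $O$, the inverse of the linear part of $\varphi_w$ maps $W$ into, and hence onto, itself.
Finally, $W\neq\R^d$, because $E$ meets $O$ and has empty interior.

\begin{lemma}\label{lem:rigid}
Let $B$ be a ball that meets $E$.
If $\eta_n\to\id$ and $\eta_n(E\cap B)\subseteq E$ for all $n$, then $r(\eta_n)=1$ for all large $n$.
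\end{lemma}

\begin{proof}
Since $E\cap O$ is dense in $E$, we may assume that $B\subseteq O$.
Let $\pi\neq0$ be the orthogonal projection onto $W^\perp$.
It suffices to show that $\pi\circ\eta_n=\pi$ for large $n$, as comparing the norms of the linear parts then gives $r(\eta_n)=1$.

Suppose not.
Along a subsequence we can write $\pi\circ(\eta_n-\id)=\varepsilon_n\zeta_n$, where $0<\varepsilon_n\to0$ and the affine maps $\zeta_n\colon\R^d\to W^\perp$ converge to an affine map $\zeta\neq0$.
The set $E\cap B$ contains a piece, so its affine hull is $\R^d$.
Hence there is a ball $B'$, centred at a point $x\in E$, whose closure lies in $B$ and contains no zero of $\zeta$.
Let $F_\sigma$ be the flow of the vector field $\zeta$.
Choose $\tau>0$ and a closed ball $K$ about $x$ with $F_\sigma K\subseteq B'$ for $0\leqslant\sigma\leqslant2\tau$.

For large $n$ and all $y\in E\cap B'$, the points $\eta_ny\in E$ and $y+\varepsilon_n\zeta_n(y)$ differ by a vector of $W$ and are joined by a segment in $O$.
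So $\id+\varepsilon_n\zeta_n$ maps $E\cap B'$ into $E$.
The iterates $(\id+\varepsilon_n\zeta_n)^{\lfloor\sigma/\varepsilon_n\rfloor}$ converge to $F_\sigma$, uniformly on $K$ and for $0\leqslant\sigma\leqslant2\tau$.
Therefore $F_\sigma(E\cap K)\subseteq E$ for these $\sigma$.
Put $A=F_\tau(E\cap K)$.
Then $\mu(A)>0$, since $F_\tau$ is an invertible affine map, and $F_\sigma A\subseteq E$ for $|\sigma|\leqslant\tau$.

Apply Lemma~\ref{lem:dense} to $A$ with $\delta=1/n$ to get a word $w_n$.
Let $r_nQ_n$ be the linear part of $\varphi_{w_n}$, where $r_n>0$ and $Q_n$ is orthogonal.
We may assume that $Q_n\to Q$ and that the pieces $\varphi_{w_n}E$ converge to a point $a\in A$.
Since $QW=W$, the vector $v=Q^{-1}\zeta(a)$ is a nonzero element of $W^\perp$.
Given $y\in E$, choose $y_n\in E\cap\varphi_{w_n}^{-1}A$ with $y_n\to y$.
For each real $\sigma$ we have
\[
\varphi_{w_n}^{-1}F_{r_n\sigma}\varphi_{w_n}y_n\longrightarrow y+\sigma v ,
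\]
and $F_{r_n\sigma}\varphi_{w_n}y_n\in E$ for large $n$.
If $y+\sigma v\in O$, then the points on the left eventually lie in $O$, and so in $E$ by Lemma~\ref{lem:preserve}.
Thus $y+\sigma v\in E$ whenever $y\in E$ and $y+\sigma v\in O$.
This gives $v\in W$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
We may assume that $\rho=r(f)<1$.
Apply Lemma~\ref{lem:dense} with $A=f^nE$ and $\delta=\rho^n$ to get a word $w_n$, and put $h_n=\varphi_{w_n}^{-1}f^n$.
Then $r(h_n)>1$, every point of $E$ is within distance $\rho^n$ of $h_nE$, and $h_nE\cap O\subseteq E$ by Lemma~\ref{lem:preserve}.

Choose $z\in E$ and $0<\varepsilon<1$ with $B(z,3\varepsilon)\subseteq O$.
Apply Lemma~\ref{lem:compact}, taking $K$ to be the closure of $B(z,\varepsilon)$.
Each set $g_{n,i}E$ lies in $h_nE\cap O$, and hence in $E$.
In the limit, the finitely many closed sets $g_iE$ cover $E\cap B(z,\varepsilon)$.
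So one of them, say $g_1E$, contains $E\cap B$ for some ball $B$ that meets $E$.
The maps $\eta_n=g_{n,1}g_1^{-1}$ now satisfy the hypotheses of Lemma~\ref{lem:rigid}.
Hence $r(g_{m,1})=r(g_{n,1})$ for some $m>n$.
But $r(g_{n,1})\in\rho^n\Gamma_\Phi$ and $r(g_{m,1})\in\rho^m\Gamma_\Phi$, so $\rho^{m-n}\in\Gamma_\Phi$.
\end{proof}

\subsection{Conical points}

By a \textbf{cone} we mean a closed set $X$, possibly empty, with $tX=X$ for all $t>0$.
A closed set is \textbf{conical at} $y$ if it agrees with $y+X$ near $y$ for some cone $X$.
Finite unions and intersections of sets that are conical at $y$ are conical at $y$.
The following lemma is classical \cite[Chapters~1 and~2]{RS72}; we include the short proof.

\begin{lemma}\label{lem:polyhedron}
A compact set that is conical at every point is a polyhedron.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.
Let $Y$ be the set, let $y\in Y$, and let $K$ be a small closed cube centred at $y$.
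By induction, $Y$ meets each facet of $K$ in a polyhedron.
Now $Y\cap K$ consists of $y$ and the segments joining $y$ to these polyhedra, so it is a polyhedron.
Finitely many such cubes cover $Y$.
\end{proof}

\begin{lemma}\label{lem:radial}
Suppose that $E$ is conical at $y\neq0$ and that $\g_y$ contains a dilating field $\xi$ with $\xi(0)=0$.
Then the indicator function of $E$ is constant near $y$ on the line $\R y$.
\end{lemma}

\begin{proof}
Let $E$ agree with $y+X$ near $y$, where $X$ is a cone.
Let $M$ be the linear space of all $v$ such that $X+\tau v=X$ for every real $\tau$.
Take $z\in y+M$ near $y$.
Then $E$ agrees with $z+X$ near $z$, and $\xi\in\g_z$.
Put $h_n(u)=n(u-z)$.
On any given ball, and for large $n$, the set $h_nE$ agrees with $X$ and is preserved by $h_n\exp(\tau\xi/n)h_n^{-1}$.
These maps converge to the translation by $\tau\xi(z)$.
As $X$ is closed and $\tau$ is arbitrary, it follows that $\xi(z)\in M$.

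Since $\xi$ is linear, we deduce that $\xi(y)\in M$ and $\xi M\subseteq M$.
Since $\xi$ is invertible, $y\in M$, which proves the lemma.
\end{proof}

\subsection{Sets with two independent generating systems}

Here we prove Theorem~\ref{thm:cobham}.
Note that $\alpha$, $\mu$, and the spaces $\g_x$ depend only on $E$, and that Lemma~\ref{lem:compact} applies to both systems.
We write $\psi_v$ for the compositions of maps of $\Psi$.

Let $Z\subseteq E$ be the closure of the set of points at which $E$ is not conical.
A similarity that preserves $E$ on an open set also preserves $Z$ there.
By Lemma~\ref{lem:polyhedron} it is enough to show that $Z$ is empty, so we suppose that it is not.

A \textbf{patch} is a pair $(P,U)$, where $U$ is a ball and $P$ is an affine subspace through its centre with $P\cap U\subseteq Z$.
Its dimension is that of $P$.
Patches of dimension $0$ exist, and we let $j$ be the largest dimension of a patch.

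\begin{lemma}\label{lem:manifold}
Let $\Sigma\subseteq Z$ be a $C^1$ submanifold of $\R^d$, let $x\in\Sigma$, and let the linear space $L$ be tangent to $\Sigma$ at $x$.
Apply Lemma~\ref{lem:compact} to either system, with $h_n(y)=n(y-x)$, $\varepsilon=1$, and $K$ the closed unit ball.
Then $L\cap B(0,1)\subseteq\bigcup_ig_iZ$.
In particular, $\dim\Sigma\leqslant j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compact}(b) we have $h_nZ\cap B(0,1)\subseteq\bigcup_ig_{n,i}Z$.
Every point of $L$ is a limit of points of $h_n\Sigma$, and the inclusion follows.
One of the closed sets $g_iZ$ then contains a nonempty open subset of $L$, so there is a patch with subspace $g_i^{-1}L$.
\end{proof}

Define the \textbf{weight} of a patch as
\[
\theta(P,U)=\sup\left\{t^{-\alpha}\mu(B(y,t)) : y\in P,\ B(y,t)\subseteq U\right\}.
\]
Let $\theta_0$ be the infimum of the weights of the patches of dimension $j$.
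Such a patch is called \textbf{light} if its weight is less than $\theta_0+c$, where $c$ is the constant in Theorem~\ref{thm:osc}.
The centre of a light patch is called a light point.
Shrinking the ball does not increase the weight, so if $(P,U)$ is light then every point of $P\cap U$ is light.
Let $W_x$ be the space of constant fields in $\g_x$, regarded as a subspace of $\R^d$.

The purpose of these definitions is that a light patch leaves room for only one piece of each system.
Comparing the two pieces produces local symmetries.

\begin{proposition}\label{pro:light}
For every light point $x$ there is a light point $x'$ such that $\g_{x'}$ contains a dilating field and
\[
\dim W_{x'}\geqslant\dim\{\xi(x):\xi\in\g_x\}.
\]
\end{proposition}

\begin{proof}
Let $(P,U)$ be a light patch centred at $x$.
Put $L=P-x$ and $h_n(y)=n(y-x)$.
Apply Lemma~\ref{lem:manifold} to $\Sigma=P\cap U$, first for $\Phi$ and then for $\Psi$.
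Along a common subsequence we obtain maps $g_{n,i}\to g_i$ from $\Phi$ and maps $f_{n,i}\to f_i$ from $\Psi$.

Consider the finitely many compact sets $g_iE$, $g_iZ$, $f_iE$, and $f_iZ$.
Their intersections with $L$ have nowhere dense boundaries in $L$, so some point of $L\cap B(0,1)$ lies on none of these boundaries.
Choose a ball $V\subseteq B(0,1)$ about this point, so small that each of the compact sets either contains $L\cap V$ or misses $\overline V$.
We also take the radius of $V$ to be less than every ratio in $\Phi$ and $\Psi$.
By Lemma~\ref{lem:manifold}, we can number the maps so that $g_1Z$ and $f_1Z$ both contain $L\cap V$.

Let $y\in L$ and $B(y,t)\subseteq V$.
For large $n$, the ball $h_n^{-1}B(y,t)$ is centred on $P$ and lies in $U$.
Weak convergence and Lemma~\ref{lem:compact}(c) give
\begin{equation}\label{eq:weight}
\sum_i\mu_{g_i}(B(y,t))\leqslant\liminf_n\mu_{h_n}(B(y,t))\leqslant\theta(P,U)\,t^\alpha .
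\end{equation}
Hence $(P',U')=(g_1^{-1}L,\,g_1^{-1}V)$ is a light patch; let $x'$ be its centre.
Suppose that $g_iE$ contains $L\cap V$ for some $i\neq1$.
Then the $i$-th term in \eqref{eq:weight} is always at least $ct^\alpha$, and so $\theta(P',U')\leqslant\theta(P,U)-c<\theta_0$, which is impossible.
Therefore $g_iE$ misses $\overline V$ for every $i\neq1$, and so does $g_{n,i}E$ for large $n$.
The same argument applies to $\Psi$.
Thus, for large $n$,
\begin{equation}\label{eq:single}
g_{n,1}E\cap V=h_nE\cap V=f_{n,1}E\cap V .
\end{equation}

Write $g_{n,1}=h_n\varphi_{w_n}$ and $f_{n,1}=h_n\psi_{v_n}$.
The maps $\gamma_n=f_{n,1}^{-1}g_{n,1}=\psi_{v_n}^{-1}\varphi_{w_n}$ converge and, by \eqref{eq:single}, they preserve $E$ on $\frac12U'$ for large $n$.
If $r(\gamma_m)=r(\gamma_n)$ then
\[
\frac{r(\varphi_{w_m})}{r(\varphi_{w_n})}=\frac{r(\psi_{v_m})}{r(\psi_{v_n})}\in\Gamma_\Phi\cap\Gamma_\Psi=\{1\}.
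\]
But $r(\varphi_{w_n})\leqslant1/n$, so $r(\gamma_n)$ is not eventually constant.
By Lemma~\ref{lem:cartan}, $\g_{x'}$ contains a dilating field.

Finally, let $\xi\in\g_x$, and let $\tau$ be such that $|\tau\xi(x)|$ is less than a quarter of the radius of $V$.
The maps $\kappa_n=h_n\exp(\tau\xi/n)h_n^{-1}$ converge to the translation $\kappa$ by $\tau\xi(x)$, and they preserve $h_nE$ on $V$ for large $n$.
Also, both $g_{n,1}$ and $\kappa_ng_{n,1}$ eventually map $\frac12U'$ into $V$.
By \eqref{eq:single}, the maps $g_{n,1}^{-1}\kappa_ng_{n,1}$ then preserve $E$ on $\frac12U'$, and so does their limit $g_1^{-1}\kappa g_1$.
Hence the linear part of $g_1^{-1}$ takes $\xi(x)$ into $W_{x'}$, which gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cobham}]
Let $q$ be the largest value of $\dim W_x$ at a light point $x$.
By Proposition~\ref{pro:light},
\begin{equation}\label{eq:rank}
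\dim\{\xi(y):\xi\in\g_y\}\leqslant q\qquad\text{for every light point }y.
\end{equation}
Apply the proposition to a light point at which $q$ is attained, and move the origin to the resulting point $x'$.
Then $0$ is the centre of a light patch $(P,U)$, the space $W_0$ has dimension $q$, and $\g_0$ contains a dilating field $\xi$.
By composing the flows of a basis, we see that all sufficiently short translations in $W_0$ preserve $E$ on one ball about $0$.

Every $y\in P$ near $0$ is light and has $\g_y\supseteq\g_0$, so $\xi(y)\in W_0$ by \eqref{eq:rank}.
Since $\xi$ is an injective affine map, this shows that $j\leqslant q$.
In particular $\xi(0)\in W_0$, and after subtracting this constant field we may assume that $\xi$ is linear.

Next let $y\in Z$ be near $0$, and suppose that $\xi(y)\notin W_0$.
The points $\exp(\tau\xi)y+w$, for small $\tau\in\R$ and small $w\in W_0$, then form a submanifold of dimension $q+1>j$ contained in $Z$.
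This contradicts Lemma~\ref{lem:manifold}.
So, near $0$, the set $Z$ is contained in the $q$-dimensional space $\xi^{-1}W_0$.
It also contains a neighbourhood of $0$ in $W_0$, because $0\in Z$.
Hence $\xi^{-1}W_0=W_0$, and there is a ball $B$ about $0$ such that $Z\cap B=W_0\cap B$ and $\xi\in\g_y$ for all $y\in B$.

Consider an open radius of $B$.
If it lies in $W_0$, then it lies in $E$.
Otherwise it misses $Z$, and by Lemma~\ref{lem:radial} it either lies in $E$ or is disjoint from $E$.
Therefore $E$ is conical at $0$.
Translating, we find that $E$ is conical at every point of $W_0$ near $0$.
It is also conical at every point of $B\setminus W_0$.
So $0\notin Z$, and this contradiction completes the proof.
\end{proof}

\subsection{Orders of a reptile}

Matou\v{s}ek and Safernov\'a \cite{MS11} and Kyn\v{c}l and Pat\'akov\'a \cite{KP17} restricted the orders of a simplex by using the linear equations that a tiling imposes on its edge lengths.
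We use the analogous equations for facets, for all tilings at once, and apply the maximum principle of Perron--Frobenius theory to their Galois conjugates.

\begin{proof}[Proof of Theorem~\ref{thm:reptile}]
Comparing volumes shows that the maps in a tiling of order $k$ have ratio $k^{-1/d}$.
They generate $T$ and satisfy the open set condition, with $O$ the interior of $T$.
If two orders are multiplicatively independent, then $T$ is a polyhedron by Theorem~\ref{thm:cobham}.
Otherwise all orders are powers of one integer $b$, and we can take $D=\{1,b,\dots,b^{d-1}\}$.
It remains to find $D$ when $T$ is a polyhedron and $d\geqslant2$.

Every piece has nonempty interior, so $T$ is the closure of its interior, and hence a finite union of $d$-simplices.
For a hyperplane $H$, let $a(H)$ be the $(d-1)$-volume of $T\cap H$.
Let $\mathcal F$ be the set of supporting hyperplanes $H$ of $T$ with $a(H)>0$.
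Each contains a facet of the convex hull of $T$, so $\mathcal F$ is finite.
It is also nonempty.
Indeed, in some ball $B$ the set $T$ agrees with a half-space whose boundary $H_0$ passes through the centre.
Some small piece $\varphi_wT\subseteq B$ meets $H_0$ in positive $(d-1)$-volume, and then $\varphi_w^{-1}H_0\in\mathcal F$.

Let $\Phi$ be a tiling of order $k=s^d$, where $s>0$, and let $H\in\mathcal F$.
At almost every point of $\varphi T\cap H$, the piece $\varphi T$ contains a half-ball on the side of $H$ that contains $T$.
So the sets $\varphi T\cap H$, for $\varphi\in\Phi$, meet pairwise in null sets, and
\begin{equation}\label{eq:facets}
s^{d-1}a(H)=\sum_\varphi a(\varphi^{-1}H),
\end{equation}
where the sum is over those $\varphi\in\Phi$ with $\varphi^{-1}H\in\mathcal F$.
Call these hyperplanes $\varphi^{-1}H$ the \textbf{successors} of $H$ under $\Phi$.
Let $\mathcal C$ be a minimal nonempty subset of $\mathcal F$ that contains the successors of its members under all tilings of all orders.

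Let $\sigma$ be a field automorphism of $\C$, and put $u(H)=\sigma(a(H))/a(H)$.
Since $s^d$ is an integer, $\omega=\sigma(s^{d-1})/s^{d-1}$ is a root of unity.
Applying $\sigma$ to \eqref{eq:facets} gives
\[
\omega\,u(H)=\sum_\varphi\frac{a(\varphi^{-1}H)}{s^{d-1}a(H)}\,u(\varphi^{-1}H),
\]
where the coefficients are positive and sum to $1$.
If $H$ maximises $|u|$ on $\mathcal C$, it follows that $u(H')=\omega u(H)$ for every successor $H'$ of $H$ under $\Phi$.
So the set of maximisers is closed under taking successors, and by minimality it is all of $\mathcal C$.
Thus, for every $H\in\mathcal C$ and every successor $H'$ under $\Phi$, the number $a(H')/(s^{d-1}a(H))$ is fixed by $\sigma$.
As $\sigma$ was arbitrary, this number is rational.

Now fix $H\in\mathcal C$.
Since $s=k/s^{d-1}$, we have shown that for every order $k$ there is some $H'\in\mathcal C$ such that $k^{1/d}$ is a rational multiple of $a(H)/a(H')$.
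Two orders with the same $H'$ have the same $d$-th-power-free part.
Hence there are at most $|\mathcal C|$ such parts, and we take $D$ to be the set of them.
\end{proof}

\end{document}
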